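\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{Corollary}[thm]{Corollary}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\def\C{{\mathbb C}}
\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\eps{\varepsilon}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}

\title[The Anderson Model with Cauchy Tails]{The Anderson Model with Cauchy Tails:\\ Subordination, Localization Length\\ and Diffusive Bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Anderson model on $\Z^d$ whose single-site density is lower semicontinuous and bounded below by a multiple of the Cauchy density. In every dimension, at every energy and for every strength of the disorder, we prove three upper bounds predicted by the theory of metals. A wire of length $L$ with $N$ sites in its cross-section has mean conductance $O(N/L)$. Its localization length is $O(N)$. The mean square displacement of a particle on $\Z^d$ at time $t$ is $O(t)$.

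The first bound is motivated by the work of Belinschi, Ko\l{}odziejek and Szpojankowski on free perpetuities. We show that subordination with respect to a Cauchy variable persists, as an inequality, for real non-symmetric matrices. It follows that the fractional moments of the transmission matrix decay at least as fast as those of a critical free multiplicative random walk.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Problem description and motivation}

Let $\Delta$ be the adjacency operator of $\Z^d$ and let $(V_x)_{x\in\Z^d}$ be i.i.d.\ real random variables with density $\rho$. The Anderson model is the operator
\[
H=\Delta+V\qquad\text{on }\ell^2(\Z^d).
\]
We write $H_\Lambda$ for its restriction to $\Lambda\subset\Z^d$.

Fix an energy $E\in\R$ and a set $W\subset\Z^{d-1}$ with $N$ elements. For $L\geq1$, the wire of length $L$ is $\Lambda=\{0,\ldots,L\}\times W$. Attaching an ideal lead to each site of the two end faces amounts to adding $-i\Gamma$ to $H_\Lambda$, where $\Gamma$ is the indicator function of these faces. Let $G_{L,0}$ be the $N\times N$ block of $(H_\Lambda-E-i\Gamma)^{-1}$ which maps the first face to the last one. The transmission matrix is
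\[
T_L=4\,G_{L,0}^*\,G_{L,0},\qquad 0\leq T_L\leq 1,
\]
and $\Tr T_L$ is the Landauer conductance. If $\E\log^+|V_0|<+\infty$, the transfer matrices of the infinite wire have Lyapunov exponents $\pm\lambda_1,\ldots,\pm\lambda_N$, which we order as $0\leq\lambda_1\leq\cdots\leq\lambda_N$. The number $1/\lambda_1$ is the localization length.

The physical theory \cite{Th77,Do82,MPK88,Be97} predicts that this model never conducts better than an ordinary metal. This leads to three problems, each for a fixed law of the disorder.
\begin{enumerate}
\item[(P1)] (Ohm's bound.) Show that $\E\Tr T_L\leq CN/L$.
\item[(P2)] (Thouless' bound.) Show that $1/\lambda_1\leq CN$.
\item[(P3)] (Diffusive bound.) Show that $M(t)\leq Ct$, where
\[
M(t)=\E\sum_{x\in\Z^d}|x|^2\,\bigl|e^{-itH}(0,x)\bigr|^2.
\]
\end{enumerate}
All three orders are expected to be attained at weak disorder when $d\geq3$. Problem (P3) is the upper half of the quantum diffusion conjecture, which is stated for uniform potentials in \cite[Problem 3]{Si00}.

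Positivity of $\lambda_1$ is classical \cite{GM89}, but its proof gives no rate. For strips in $\Z^2$ and bounded densities, Bourgain \cite{Bo13} showed that $1/\lambda_1\leq\exp(N^{1+o(1)})$. Binder, Goldstein and Voda \cite{BGV15} bounded the localization length by $\exp(CN^2)$ for heavy-tailed densities and more general transverse operators. We know of no earlier polynomial bound. Such bounds do exist for random band matrices \cite{Sc09,Dr25}, where whole blocks of entries are random. The results on (P1) and (P3) known to us concern either the localized regime \cite{AW15}, or limits in which the disorder vanishes as the length or the time grows \cite{BBR12,ESY07,BDH25}. Localization is not expected to hold in general. Indeed, the recent preprint \cite{OAI26} obtains absolutely continuous spectrum for weak uniform disorder in $d\geq3$.

We solve (P1)--(P3) under the following assumption, which is in force throughout the paper:
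\begin{equation}\tag{C}\label{eq:C}
\rho\text{ is lower semicontinuous and }\ \inf_{v\in\R}\,(1+v^2)\rho(v)>0.
\end{equation}
It holds for the Cauchy law of any width, which gives the Lloyd model \cite{Ll69}, and for the convolution of an arbitrary law with a Cauchy law. It also holds for a uniform or Gaussian law mixed with an arbitrarily small fraction of a Cauchy law. Multiplying $V$ by a small constant preserves \eqref{eq:C}.

\begin{remark}
Our proofs use the tails of $\rho$ in an essential way. They do not cover the pure uniform or Gaussian laws, and they give no lower bounds on transport.
\end{remark}

\subsection{Fractional moments and the localization length}

Our motivation for (P1) is a result of Belinschi, Ko\l{}odziejek and Szpojankowski \cite[Section 3]{BKS25}. Let $\Pi_n$ be the symmetrized product of $n$ free copies of a positive, non-constant variable with unit mean and finite variance. They show that for $s\in(0,1)$,
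\begin{equation}\label{eq:free}
\tau\bigl((\Pi_n/n)^s\bigr)\sim\frac{c_s}{n},
\end{equation}
where $c_s$ is of order $1/s$ for small $s$. They then obtain the decay of $\Pi_n$ itself by letting $s$ tend to $0$ with $n$.

A wire is also described by a long product of non-commuting factors. These factors are not free, even asymptotically, since each contains only $N$ random variables. Nevertheless, the free rate remains an upper bound.

\begin{thm}\label{thm:frac}
There is a constant $C_1$, depending only on $d$ and $\rho$, such that for all $E$, $W$ and $L$ the following hold.
\begin{enumerate}
\item[(i)] For every $a\geq0$,
\[
\E\log\det\bigl(1+T_L\sinh^2a\bigr)\leq C_1\frac{N}{L}\,a^2.
\]
\item[(ii)] For every $s\in(0,1]$,
\[
\frac1N\,\E\Tr T_L^s\leq\frac{C_1}{L}\int_0^{+\infty}\frac{\dd x}{\cosh^{2s}x}\leq\frac{4^sC_1}{2sL}.
\]
In particular, $\E\Tr T_L\leq C_1N/L$.
\end{enumerate}
\end{thm}

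The integral in (ii) is the $s$-th moment of the bimodal distribution predicted for the transmission eigenvalues of a metal, see \cite{Be97}. The case $s=1$ is (P1). Taking $s$ of order $1/L$ gives (P2), together with a bound on every other exponent.

\begin{thm}\label{thm:lyap}
If $\E\log^+|V_0|<+\infty$, then for all $E$ and $W$,
\[
\lambda_k\geq\frac{k}{e\,C_1N},\qquad k=1,\ldots,N.
\]
\end{thm}

\subsection{Subordination}

Our averaging step has an analogue in \cite{BKS25}, the subordination formula
\[
\tau\bigl((z-\mathbb B-\mathbb{AXA})^{-1}\bigr)=\tau\bigl((z-\mathbb B+f(z)\mathbb A^2)^{-1}\bigr),
\]
valid for possibly unbounded self-adjoint variables with $\mathbb X$ free from $(\mathbb A,\mathbb B)$. Averaging over $\mathbb X$ thus replaces it with a complex scalar. If $\mathbb X$ has the Cauchy law of width $\gamma$, the equations for $f$ in \cite[Section 5]{BKS25} give $f\equiv i\gamma$. In this case the formula also holds for an independent scalar variable, where it is Lloyd's identity \cite{Ll69}, and it can be applied to one site after another.

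Lloyd's identity computes the density of states, which does not detect transport. To detect it we pass to the non-symmetric matrix $e^uHe^{-u}$, with $u$ real and diagonal, and linearize it by a $2\times2$ block matrix. For a real square matrix $A$ and a positive diagonal matrix $\Gamma$, set
\begin{equation}\label{eq:Z}
Z(A,\Gamma)=\det\begin{bmatrix}\Gamma&-A^\top\\ A&\Gamma\end{bmatrix}.
\end{equation}
The main new observation is that subordination now becomes an inequality.

\begin{thm}\label{thm:sub}
Let $\xi_x$ be independent standard Cauchy variables and let $\gamma_x\geq0$. Write $\gamma=\diag(\gamma_x)$ and $\gamma\xi=\diag(\gamma_x\xi_x)$. Then
\[
\E\log Z(A+\gamma\xi,\Gamma)\leq\log Z(A,\Gamma+\gamma),
\]
with equality if $A$ is symmetric.
\end{thm}

For constant $\gamma>0$ and $\Gamma\to0$, this gives
\[
\E\log|\det(A+\gamma\xi)|\leq\tfrac12\log\det(A^\top A+\gamma^2).
\]
Haagerup and Schultz \cite[Section 4]{HS09} proved the corresponding equality, for the Fuglede--Kadison determinant, when $\xi$ is a ratio of two free circular elements. So the upper bound is again the value in a free model.

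Several ingredients have counterparts in the physics literature. Conjugation by $e^u$ is the imaginary gauge transformation of \cite{CT73,HN96}. The determinant in Theorem \ref{thm:frac} (i) is the generating function used by Nazarov \cite{Na94}. The comparison system, which has a lead at every site, is the one used to model dephasing in \cite{DP90}. A comparison with an electrical network in a similar spirit was found for reinforced random walks by Poudevigne \cite{Po24}.

\subsection{Transport in infinite volume}

The same inequality solves (P3). It also shows that the conductivity, in the form of the Kubo formula used in \cite{AG98}, is finite at every energy.

\begin{thm}\label{thm:diff}
There is a constant $C_2$, depending only on $d$ and $\rho$, such that:
\begin{enumerate}
\item[(i)] for all $E\in\R$ and $\eta>0$,
\[
\eta^2\sum_{x\in\Z^d}|x|^2\,\E\bigl|(H-E-i\eta)^{-1}(0,x)\bigr|^2\leq C_2;
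\]
\item[(ii)] for all $t\geq0$, we have $M(t)\leq C_2\,t$.
\end{enumerate}
\end{thm}

The underlying estimate holds on any graph of bounded degree, and we record one spectral consequence.

\begin{thm}\label{thm:rec}
On a connected recurrent graph of bounded degree, such as $\Z^2$, the operator $\Delta+V$ almost surely has no absolutely continuous spectrum.
\end{thm}

\subsection{An explicit example}

For the Lloyd model, with or without additional disorder, the constants can be made explicit.

\begin{proposition}\label{prop:lloyd}
Suppose that $\rho$ is the convolution of a probability measure with the Cauchy law of width $\gamma\in(0,1]$. Then:
\begin{enumerate}
\item[(i)] Theorems \ref{thm:frac} and \ref{thm:lyap} hold with $C_1=80/\gamma$;
\item[(ii)] for every $\eta>0$,
\[
\int_0^{+\infty}e^{-2\eta t}M(t)\,\dd t\leq\frac{d}{2\eta^2(\eta+\gamma)}.
\]
\end{enumerate}
\end{proposition}

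The mean free path of the Lloyd model is of order $1/\gamma$. Part (i) therefore bounds the localization length by a multiple of the number of channels times the mean free path, as Thouless predicted. The right-hand side of (ii) is exactly Drude's value: it is the Laplace transform of the solution of $M''(t)=4d\,e^{-2\gamma t}$ with $M(0)=M'(0)=0$.

\subsection{Organization of the paper}

Section \ref{sec:2} introduces scattering matrices, a determinantal energy attached to them, and a decomposition of $\rho$ into Cauchy laws. In Section \ref{sec:3} we prove Theorem \ref{thm:sub} and deduce that the mean energy is dominated by the Dirichlet form of the graph. Section \ref{sec:4} applies this to wires, and Section \ref{sec:5} to infinite graphs. The two parts of Proposition \ref{prop:lloyd} are proved at the ends of these last two sections.

\section{Background and notation}\label{sec:2}

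\subsection{Graphs and scattering matrices}

In this section and the next, $\Lambda$ is a finite graph whose degrees are at most $q$. Real functions on $\Lambda$ are identified with diagonal matrices, $\|\cdot\|_2$ is the Hilbert--Schmidt norm, and
\[
A_u=e^uAe^{-u}.
\]
For an edge $b=\{x,y\}$ we put $|\nabla_bu|=|u_x-u_y|$. The Dirichlet form is $\cD(u)=\sum_b|\nabla_bu|^2$.

A real symmetric matrix $H$ is called \emph{admissible} if $|H(x,y)|\leq1$ for adjacent $x,y$, and $H(x,y)=0$ for all other pairs $x\neq y$. The diagonal is unrestricted, so it may absorb the energy $E$.

Let $H$ be real symmetric, let $\Gamma\geq0$ be diagonal, and suppose that $H-i\Gamma$ is invertible. The scattering matrix is
\[
S(H,\Gamma)=1+2i\,\Gamma^{1/2}(H-i\Gamma)^{-1}\Gamma^{1/2}.
\]
If $\Gamma>0$, then
\begin{equation}\label{eq:cayley}
S(H,\Gamma)=(K+i)(K-i)^{-1},\qquad K=\Gamma^{-1/2}H\Gamma^{-1/2}.
\end{equation}
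Hence $S(H,\Gamma)$ is unitary and symmetric, and by continuity the same is true for $\Gamma\geq0$. When the diagonal of $H$ has a joint density, $H-i\Gamma$ is almost surely invertible, because its determinant is a nonzero polynomial in the diagonal entries.

\subsection{A determinantal energy}

For a unitary matrix $S$ and $u\colon\Lambda\to\R$, define
\[
F(S,u)=\log\det\frac{1+(S_u)^*S_u}{2}=\log\det\frac{e^{2u}+S^*e^{2u}S}{2}-2\Tr u.
\]

\begin{lemma}\label{lem:F}
For every unitary $S$ and all real functions $u,\chi$:
\begin{enumerate}
\item[(i)] $0\leq F(S,u)\leq\frac12\sum_{x,y}|S(x,y)|^2\sinh^2(u_x-u_y)$;
\item[(ii)] $\lim_{\eps\to0}\eps^{-2}F(S,\eps u)=\frac12\|[S,u]\|_2^2$;
\item[(iii)] $F(S,u+\chi)\leq2F(S,u)+8\|\chi\|_2^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $e^{\ell_j}$ be the singular values of $S_u$. Since $|\det S_u|=1$, we have $\sum_j\ell_j=0$, and so
\begin{equation}\label{eq:logcosh}
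F(S,u)=\sum_j\log\cosh\ell_j.
\end{equation}
Now $0\leq\log\cosh\ell\leq\frac12\sinh^2\ell$, while
\begin{align*}
\sum_j\sinh^2\ell_j&=\tfrac14\bigl(\|S_u\|_2^2+\|(S_u)^{-1}\|_2^2-2|\Lambda|\bigr)\\
&=\sum_{x,y}|S(x,y)|^2\sinh^2(u_x-u_y).
\end{align*}
This gives (i). Part (ii) follows from \eqref{eq:logcosh} and the expansion
\[
(S_{\eps u})^*S_{\eps u}=1+2\eps(S^*uS-u)+O(\eps^2).
\]

For (iii), let $Y\colon\C^\Lambda\to\C^\Lambda\oplus\C^\Lambda$ be given by $Y\psi=2^{-1/2}(\psi,S\psi)$, and put $\hat u=u\oplus u$, $\hat\chi=\chi\oplus\chi$. Up to an affine function of $t$, the function $g(t)=F(S,u+t\chi)$ equals $\log\det(Y^*e^{2\hat u+2t\hat\chi}Y)$. If $P$ is the orthogonal projection onto the range of $e^{\hat u+t\hat\chi}Y$, then
\[
g''(t)=4\Tr(P\hat\chi^2)-4\Tr(P\hat\chi P\hat\chi)\leq4\Tr\hat\chi^2=8\|\chi\|_2^2.
\]
Thus $g(1)+g(-1)\leq2g(0)+8\|\chi\|_2^2$, and $g(-1)\geq0$ by (i).
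\end{proof}

We will use the increasing function $\varphi(t)=t^2e^{2t}$, $t\geq0$.

\begin{lemma}\label{lem:det}
Let $H$ be admissible, $\Gamma>0$ and $S=S(H,\Gamma)$.
\begin{enumerate}
\item[(i)] We have $F(S,u)=\log Z(H_u,\Gamma)-\log Z(H,\Gamma)$.
\item[(ii)] Let $\delta\in(0,1]$. If $|\nabla_bu|=0$ for every edge $b$ having an endpoint $x$ with $\Gamma_x<\delta$, then
\[
F(S,u)\leq3\delta^{-2}\sum_b\varphi(|\nabla_bu|).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq:cayley},
\[
e^{2u}+S^*e^{2u}S=2(K+i)^{-1}\bigl(Ke^{2u}K+e^{2u}\bigr)(K-i)^{-1}.
\]
Taking determinants gives
\begin{equation}\label{eq:FK}
F(S,u)=\log\det\bigl(1+(K_u)^\top K_u\bigr)-\log\det(1+K^2).
\end{equation}
On the other hand, the Schur complement formula yields
\begin{equation}\label{eq:Z2}
Z(A,\Gamma)=(\det\Gamma)^2\det(1+\tilde A^\top\tilde A),\qquad\tilde A=\Gamma^{-1/2}A\Gamma^{-1/2}.
\end{equation}
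As $\Gamma$ commutes with $u$, this proves (i).

For (ii), let $B=K_u-K$. By \eqref{eq:FK} and the concavity of $\log\det$,
\begin{align*}
F(S,u)&\leq\Tr\bigl[(1+K^2)^{-1}(KB+B^\top K+B^\top B)\bigr]\\
&\leq\Tr\bigl[K(1+K^2)^{-1}(B+B^\top)\bigr]+\|B\|_2^2.
\end{align*}
The entries of $K(1+K^2)^{-1}$ have modulus at most $1/2$, and $B(x,y)=K(x,y)(e^{u_x-u_y}-1)$. Therefore $F(S,u)$ is at most
\[
\sum_{x\neq y}\Bigl(|K(x,y)|\bigl(\cosh(u_x-u_y)-1\bigr)+K(x,y)^2\bigl(e^{u_x-u_y}-1\bigr)^2\Bigr).
\]
In each nonzero term, $x$ and $y$ are adjacent and $|K(x,y)|\leq1/\delta$. It remains to use $\cosh t-1\leq\frac12\varphi(|t|)$ and $(e^t-1)^2\leq\varphi(|t|)$.
\end{proof}

\subsection{Mixtures of Cauchy laws}

Assumption \eqref{eq:C} is used only through the next lemma. It is a version of a known fact about positive sums of Poisson kernels, see \cite{BW89}.

\begin{lemma}\label{lem:mix}
There are random variables $\alpha\in\R$ and $\gamma>0$ such that $\alpha+\gamma\xi$ has density $\rho$, where $\xi$ is a standard Cauchy variable independent of $(\alpha,\gamma)$.
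\end{lemma}
\begin{proof}
The map $v\mapsto(v-i)/(v+i)$ identifies $\R\cup\{\infty\}$ with the unit circle. It sends the standard Cauchy law to the uniform measure, and the family of all Cauchy laws to the family of Poisson kernels. The density $\rho$ becomes $h(v)=\pi(1+v^2)\rho(v)$. With $h(\infty)=\inf_\R h$, this function is strictly positive and lower semicontinuous on the circle.

Such a function is an increasing limit of positive continuous functions. Choose a continuous $f$ with $0<f\leq h$ and $\int f\geq0.9\int h$. The Poisson integrals of $f$ converge uniformly to $f$, and each of them is a uniform limit of its Riemann sums. Hence there is a finite positive combination $g$ of Poisson kernels with $0.7f\leq g\leq0.9f$. Then $h-g$ is again strictly positive and lower semicontinuous, and $\int(h-g)\leq\frac12\int h$. By iteration, $h$ is almost everywhere a countable convex combination of Poisson kernels.
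\end{proof}

From now on we write $V_x=\alpha_x+\gamma_x\xi_x$, where the pairs $(\alpha_x,\gamma_x)$ are i.i.d.\ and independent of the i.i.d.\ standard Cauchy variables $\xi_x$. Expectation over $\xi$ alone is denoted by $\E_\xi$.

\section{\texorpdfstring{Subordination for $e^uHe^{-u}$}{Subordination for exp(u) H exp(-u)}}\label{sec:3}

Our aim in this section is the following estimate.

\begin{thm}\label{thm:main}
There is a constant $C_0$, depending only on $q$ and $\rho$, with the following property. Let $H_0$ be admissible, let $\Gamma\geq0$ be diagonal, both deterministic, and let $S=S(H_0+V,\Gamma)$. Then:
\begin{enumerate}
\item[(i)] $\E F(S,w)\leq C_0\cD(w)$ whenever $\max_b|\nabla_bw|\leq1$;
\item[(ii)] $\E\|[S,w]\|_2^2\leq2C_0\cD(w)$ for every $w\colon\Lambda\to\R$.
\end{enumerate}
\end{thm}

The proof has two steps. Theorem \ref{thm:sub} replaces the Cauchy variables with absorption. A percolation argument then deals with the sites at which the absorption is small.

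\begin{proof}[Proof of Theorem \ref{thm:sub}]
By \eqref{eq:Z2}, $Z(A+\gamma\xi,\Gamma)$ is a polynomial in $\xi$ which is bounded below by $(\det\Gamma)^2$. All the logarithms are therefore integrable. By Fubini's theorem and induction, it suffices to treat the case in which $\gamma$ is supported on one site $x$.

Let $Q$ be the block matrix in \eqref{eq:Z}. Let $Q'$ be obtained from $Q$ by deleting the two rows and the two columns indexed by $x$, and let $\Sigma$ be the $2\times2$ Schur complement of $Q'$ in $Q$. The symmetric part of $Q$ is positive definite. Hence $\det Q'>0$. Since $\Sigma^{-1}$ is a principal submatrix of $Q^{-1}$, the symmetric part of $\Sigma$ is positive definite as well.

Conjugation by $\diag(1,-1)$ transforms $Q$ into $Q^\top$. This property passes to $Q^{-1}$, then to $\Sigma^{-1}$, and then to $\Sigma$. Consequently,
\[
\Sigma=\begin{bmatrix}\beta_1&-c\\ c&\beta_2\end{bmatrix},\qquad\beta_1,\beta_2>0,\quad c\in\R.
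\]
Adding $v$ to $A(x,x)$ and $g$ to $\Gamma_x$ leaves $Q'$ unchanged and turns $Z(A,\Gamma)$ into
\[
\det Q'\cdot\bigl((c+v)^2+(\beta_1+g)(\beta_2+g)\bigr).
\]

For $\beta>0$, the function $z\mapsto\log|z+c+i\beta|^2$ is harmonic near the closed upper half-plane and grows logarithmically. It is thus the Poisson integral of its boundary values. Taking $z=i\gamma_x$ and $\beta=\sqrt{\beta_1\beta_2}$, we get
\begin{align*}
\E\log\bigl((c+\gamma_x\xi_x)^2+\beta_1\beta_2\bigr)&=\log\Bigl(c^2+\bigl(\sqrt{\beta_1\beta_2}+\gamma_x\bigr)^2\Bigr)\\
&\leq\log\bigl(c^2+(\beta_1+\gamma_x)(\beta_2+\gamma_x)\bigr),
\end{align*}
because $2\sqrt{\beta_1\beta_2}\leq\beta_1+\beta_2$. This is the required inequality.

If $A$ is symmetric, then $Q$ commutes with $\left[\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right]$, and so does $\Sigma$. In that case $\beta_1=\beta_2$ and equality holds.
\end{proof}

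\begin{Corollary}\label{cor:compare}
Let $H_0$ be admissible and $\Gamma>0$. Put
\[
S=S(H_0+\alpha+\gamma\xi,\Gamma),\qquad S'=S(H_0+\alpha,\Gamma+\gamma).
\]
For every real function $u$, which may depend on $(\alpha,\gamma)$ but not on $\xi$,
\[
\E_\xi F(S,u)\leq F(S',u)\qquad\text{and}\qquad\E_\xi\|[S,u]\|_2^2\leq\|[S',u]\|_2^2.
\]
\end{Corollary}
\begin{proof}
Conjugation by $e^u$ does not change the diagonal matrix $\gamma\xi$. In Lemma \ref{lem:det} (i), apply the inequality of Theorem \ref{thm:sub} to the first term and its equality case to the second. This gives the first claim. For the second one, replace $u$ with $\eps u$ and use Lemma \ref{lem:F} (i), (ii) and Fatou's lemma.
\end{proof}

Since $\gamma_x>0$ almost surely, we can fix $\delta\in(0,1]$, depending only on $q$ and $\rho$, such that
\[
\theta:=q\sqrt{2\,\P(\gamma_x<\delta)}\leq\frac{1}{2e^4(q+1)}.
\]
We call an edge \emph{weak} if it has an endpoint $x$ with $\gamma_x<\delta$.

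\begin{lemma}\label{lem:corr}
Suppose that $\max_b|\nabla_bw|\leq1$. There is a function $u=w+\chi$, determined by $w$ and $\gamma$, such that $|\nabla_bu|=0$ on weak edges and
\[
\E\|\chi\|_2^2\leq2\cD(w),\qquad\E\sum_b\varphi(|\nabla_bu|)\leq(4e^4+8q)\,\cD(w).
\]
\end{lemma}
\begin{proof}
Let $\mathcal C_x$ be the connected component of $x$ in the graph formed by the weak edges, and set $u_x=\max_{y\in\mathcal C_x}w_y$. Then $u$ is constant across weak edges. Let $r_x$ be the largest graph distance from $x$ to a point of $\mathcal C_x$.

If $r_x\geq r$, then some self-avoiding path of $r$ weak edges starts at $x$. There are at most $q^r$ candidates. The odd-numbered edges of such a path have disjoint endpoints, so they are weak independently of each other. It follows that $\P(r_x\geq r)\leq\theta^r$.

Let $\cD_{x,r}$ be the sum of $|\nabla_bw|^2$ over the edges inside the ball of radius $r$ around $x$. Summing along a geodesic and using the Cauchy--Schwarz inequality, we get $0\leq\chi_x\leq r_x$ and $\chi_x^2\leq r_x\cD_{x,r_x}$. Each edge lies in at most $(q+1)^r$ balls of radius $r$. Hence
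\begin{align*}
\E\sum_x\chi_x^2e^{4\chi_x}&\leq\sum_{r\geq1}r\,e^{4r}\theta^r\sum_x\cD_{x,r}\\
&\leq\cD(w)\sum_{r\geq1}r2^{-r}=2\cD(w).
\end{align*}
This implies the first bound. For $b=\{x,y\}$ we have $|\nabla_bu|\leq|\nabla_bw|+\max\{\chi_x,\chi_y\}$, so that
\begin{align*}
\varphi(|\nabla_bu|)&\leq\varphi(2|\nabla_bw|)+\varphi(2\chi_x)+\varphi(2\chi_y)\\
&\leq4e^4|\nabla_bw|^2+4\chi_x^2e^{4\chi_x}+4\chi_y^2e^{4\chi_y}.
\end{align*}
Summation over $b$ gives the second bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Assume first that $\Gamma>0$, and take $u=w+\chi$ from Lemma \ref{lem:corr}. We apply in turn Lemma \ref{lem:F} (iii), Corollary \ref{cor:compare}, and Lemma \ref{lem:det} (ii) with $\Gamma+\gamma$ in place of $\Gamma$:
\begin{align*}
\E F(S,w)&\leq2\,\E F(S,u)+8\,\E\|\chi\|_2^2\\
&\leq2\,\E F(S',u)+16\,\cD(w)\\
&\leq\bigl(6\delta^{-2}(4e^4+8q)+16\bigr)\cD(w).
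\end{align*}
For $\Gamma\geq0$, apply this to $\Gamma+\eps$ and let $\eps\to0$, using Fatou's lemma. This proves (i). Part (ii) follows from (i) applied to $\eps w$, by Lemma \ref{lem:F} (ii) and Fatou's lemma.
\end{proof}

\section{Transmission through a wire}\label{sec:4}

Let $\Lambda=\{0,\ldots,L\}\times W$ and let $n(x)$ denote the first coordinate of $x$. In this section $\Gamma$ is the indicator function of the end faces and $S=S(H_\Lambda-E,\Gamma)$.

\subsection{Fractional moments}

\begin{lemma}\label{lem:two}
If $w=a\,n/L$, then $F(S,w)=\log\det(1+T_L\sinh^2a)$.
\end{lemma}
\begin{proof}
The matrix $S$ is the direct sum of the identity on the interior layers, which does not contribute to $F$, and a $2N\times2N$ unitary matrix on the end faces. The block of $S$ from the first face to the last one is $2iG_{L,0}$.

Since $w$ is constant on each face, $F(S,w)$ does not change if $S$ is multiplied on either side by a unitary matrix that preserves each face and fixes the interior. By the cosine--sine decomposition, we may therefore replace the $2N\times2N$ block with a direct sum of planar rotations through angles $\vartheta_j$, where $\sin^2\vartheta_j$ are the eigenvalues of $T_L$. For one rotation $R$ and $w=(0,a)$,
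\[
\det\frac{1+(R_w)^\top R_w}{2}=\frac{2+\|R_w\|_2^2}{4}=1+\sin^2\vartheta\,\sinh^2a.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:frac}]
(i) Take $q=2d$ and $C_1=C_0$, and note that $C_0\geq2$. The function $w=a\,n/L$ has $\cD(w)=a^2N/L$. For $a\leq L$, the claim follows from Lemma \ref{lem:two} and Theorem \ref{thm:main} (i). For $a>L$ it follows from the bound
\begin{equation}\label{eq:trivial}
\log\det(1+T_L\sinh^2a)\leq2N\log\cosh a\leq2Na.
\end{equation}

(ii) Let $g=\log\cosh$, so that $\int_\R g''=2$. We have
\begin{align*}
\log\Bigl(1+\frac{\sinh^2a}{\cosh^2x}\Bigr)&=g(x+a)+g(x-a)-2g(x)\\
&=\int_{-a}^a(a-|t|)\,g''(x+t)\,\dd t.
\end{align*}
The integral of this even function of $x$ over $(0,+\infty)$ equals $a^2$. With $y=\sinh^2a$, part (i) therefore reads
\[
\E\Tr\log(1+yT_L)\leq C_1\frac NL\int_0^{+\infty}\log\Bigl(1+\frac{y}{\cosh^2x}\Bigr)\dd x,\qquad y\geq0.
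\]
For $s\in(0,1)$ and $t\geq0$,
\[
t^s=\frac{s\sin(\pi s)}{\pi}\int_0^{+\infty}\log(1+yt)\,y^{-s-1}\,\dd y.
\]
Tonelli's theorem now gives the first inequality in (ii) for $s<1$, and the case $s=1$ follows by continuity. The second inequality comes from $\cosh x\geq e^x/2$. Finally, $\int_0^{+\infty}\cosh^{-2}x\,\dd x=1$.
\end{proof}

\subsection{Lyapunov exponents}

Let $H^{(n)}$ be the restriction of $H$ to the layer $\{n\}\times W$. The transfer matrices are
\[
\Phi_L=\Psi_L\cdots\Psi_0,\qquad\Psi_n=\begin{bmatrix}E-H^{(n)}&-1\\1&0\end{bmatrix}.
\]
They are real symplectic, so they have a Cartan decomposition
\[
\Phi_L=O_1\diag(e^{X},e^{-X})\,O_2,\qquad X=\diag\bigl(x_1(L),\ldots,x_N(L)\bigr),
\]
where $O_1,O_2$ are orthogonal and symplectic and $0\leq x_1(L)\leq\cdots\leq x_N(L)$. If $\E\log^+|V_0|<+\infty$, the Furstenberg--Kesten theorem \cite{FK60}, applied to exterior powers, shows that $x_k(L)/L$ converges almost surely to a constant. This constant is $\lambda_k$. The following relation is standard, see \cite{Be97}; we verify it in our normalization.

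\begin{lemma}\label{lem:transfer}
The eigenvalues of $T_L$ are $\cosh^{-2}x_k(L)$, $k=1,\ldots,N$.
\end{lemma}
\begin{proof}
Let $f$ be supported on the first face, and let $\psi_0,\ldots,\psi_L$ be the layers of $(H_\Lambda-E-i\Gamma)^{-1}f$. Define $\psi_{-1}=-i\psi_0-f$ and $\psi_{L+1}=-i\psi_L$. Then $\psi_{n+1}+(H^{(n)}-E)\psi_n+\psi_{n-1}=0$ for $0\leq n\leq L$, that is,
\[
\begin{bmatrix}\psi_0\\ \psi_{-1}\end{bmatrix}=\Phi_L^{-1}\begin{bmatrix}-i\psi_L\\ \psi_L\end{bmatrix}.
\]
Let $U\colon\C^N\to\C^{2N}$ be the isometry $U\psi=2^{-1/2}(-i\psi,\psi)$. Since $f=-(i\psi_0+\psi_{-1})$ and $\psi_L=G_{L,0}f$, we obtain
\[
(2G_{L,0})^{-1}=-U^*\Phi_L^{-1}U.
\]
The range of $U$ is an eigenspace of $\left[\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right]$. The matrices $O_1,O_2$ commute with this matrix, so they act unitarily on the range of $U$. Hence $U^*\Phi_L^{-1}U$ has the same singular values as $U^*\diag(e^{-X},e^{X})U=\cosh X$.
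\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lyap}]
Fix $\sigma>0$ and take $s=\sigma/L$ in Theorem \ref{thm:frac} (ii). By Lemma \ref{lem:transfer}, $\Tr T_L^{\sigma/L}\to\sum_je^{-2\sigma\lambda_j}$ almost surely. Fatou's lemma gives
\[
k\,e^{-2\sigma\lambda_k}\leq\sum_{j=1}^Ne^{-2\sigma\lambda_j}\leq\frac{C_1N}{2\sigma}.
\]
For $2\sigma=eC_1N/k$ the right-hand side is $k/e$, and so $\lambda_k\geq1/(2\sigma)$.
\end{proof}

\subsection{The Lloyd model}

\begin{proof}[Proof of Proposition \ref{prop:lloyd} (i)]
Here we may take $\gamma_x=\gamma$ for all $x$. It is enough to prove Theorem \ref{thm:frac} (i) with $C_1=80/\gamma$, since the other statements were deduced from it. Put $\mu=\gamma/5$ and $\kappa=a/L$. If $\kappa>\mu/2$, the claim follows from \eqref{eq:trivial}. Assume that $\kappa\leq\mu/2$.

Let $S'=S(\Delta_\Lambda+\alpha-E,\Gamma+\gamma)$. Applying Corollary \ref{cor:compare} to $\Gamma+\eps$ and letting $\eps\to0$, we get $\E_\xi F(S,\kappa n)\leq F(S',\kappa n)$.

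We estimate $S'$ by the argument of Combes and Thomas \cite{CT73}. Let $K$ be associated with $S'$ by \eqref{eq:cayley}, and let $Y=K_{\mu n}-i$, so that $S'_{\mu n}=1+2iY^{-1}$. The antisymmetric part of $K_{\mu n}$ has norm at most $2\gamma^{-1}\sinh\mu\leq1/2$. Hence $|\Im\langle Y\psi,\psi\rangle|\geq\|\psi\|^2/2$. In particular $\|Y^{-1}\|\leq2$, and the principal submatrices of $Y$ are invertible.

Fix $0\leq m<L$ and split $\Lambda$ into $\{n\leq m\}$ and $\{n>m\}$. In the resulting block form,
\[
(Y^{-1})_{21}=-(Y_{22})^{-1}Y_{21}(Y^{-1})_{11}
\]
has rank at most $N$, because $Y_{21}$ does. Writing $r=n(x)-n(y)$, we deduce that
\[
\sum_{n(y)\leq m<n(x)}|S'(x,y)|^2e^{2\mu r}=4\|(Y^{-1})_{21}\|_2^2\leq16N.
\]
Summation over $m$ gives $\sum_{r>0}|S'(x,y)|^2\,r\,e^{2\mu r}\leq16NL$, the sum being over pairs $(x,y)$. For $r>0$ we have
\[
\sinh^2(\kappa r)\leq\kappa^2r^2e^{\mu r}\leq\kappa^2\mu^{-1}r\,e^{2\mu r}.
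\]
Since $S'$ is symmetric, Lemma \ref{lem:F} (i) yields
\[
F(S',\kappa n)\leq\frac{16NL\kappa^2}{\mu}=\frac{80}{\gamma}\,\frac NL\,a^2.
\]
We conclude by Lemma \ref{lem:two}.
\end{proof}

\section{Transport on infinite graphs}\label{sec:5}

On a graph of bounded degree $\Delta$ is bounded, so the finitely supported vectors form a core for $H=\Delta+V$. Consider finite sets $\Lambda$ which eventually contain every given site. Then $H_\Lambda$, extended by zero, converges to $H$ in the strong resolvent sense. Consequently,
\begin{equation}\label{eq:src}
f(H_\Lambda)(x,y)\to f(H)(x,y)
\end{equation}
for every bounded continuous $f\colon\R\to\C$, see \cite[Theorems VIII.20 and VIII.25]{RS80}.

\subsection{Conductivity and spreading}

Let $\Lambda_n=\{-n,\ldots,n\}^d$ and let $w_j$ be the $j$-th coordinate function. On $\Lambda_n$ we have $\max_b|\nabla_bw_j|\leq1$ and $\cD(w_j)\leq|\Lambda_n|$.

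\begin{lemma}\label{lem:limit}
For every bounded continuous $f\colon\R\to\C$,
\[
\E\sum_{x\in\Z^d}|x|^2|f(H)(0,x)|^2\leq\liminf_{n\to+\infty}\frac1{|\Lambda_n|}\sum_{j=1}^d\E\|[f(H_{\Lambda_n}),w_j]\|_2^2.
\]
\end{lemma}
\begin{proof}
For $\Lambda\ni0$, let $I(\Lambda)$ be the left-hand side with $H_\Lambda$ in place of $H$. Let $I_m$ be the infimum of $I(\Lambda)$ over finite sets $\Lambda\supset\Lambda_m$. By \eqref{eq:src} and Fatou's lemma, applied along a sequence of near-minimizers, $I(\Z^d)\leq\sup_mI_m$. By translation invariance, for $n>m$,
\[
\sum_{j=1}^d\E\|[f(H_{\Lambda_n}),w_j]\|_2^2=\sum_{x\in\Lambda_n}I(\Lambda_n-x)\geq|\Lambda_{n-m}|\,I_m.
\]
Divide by $|\Lambda_n|$ and let $n\to+\infty$.
\end{proof}

In the rest of this subsection $\Lambda=\Lambda_n$ and $w=w_j$. For $\eta>0$ we put
\[
G=(H_\Lambda-E-i\eta)^{-1},\qquad S=S(H_\Lambda-E,\eta)=1+2i\eta G,
\]
and we define $m(t)\geq0$ by $m(t)^2=\E\|[e^{-itH_\Lambda},w]\|_2^2$. Since $G=i\int_0^{+\infty}e^{iEt-\eta t}e^{-itH_\Lambda}\dd t$, Plancherel's theorem gives
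\begin{equation}\label{eq:planch}
\int_\R\E\|[S,w]\|_2^2\,\dd E=8\pi\eta^2\int_0^{+\infty}e^{-2\eta t}m(t)^2\,\dd t.
\end{equation}
Duhamel's formula gives, for every admissible $H'$, the ballistic bound
\begin{equation}\label{eq:ball}
\|[e^{-itH'},w]\|_2^2\leq t^2\|[H',w]\|_2^2\leq2t^2\cD(w).
\end{equation}
The spectrum of $H$ is unbounded, so we need a form of Theorem \ref{thm:main} (ii) which is integrated over the energy.

\begin{lemma}\label{lem:int}
There is a constant $C$, depending only on $d$ and $\rho$, such that for $\eta\in(0,1]$,
\[
\int_\R\E\|[S,w]\|_2^2\,\dd E\leq C\,\cD(w).
\]
\end{lemma}
\begin{proof}
We first note that for any real symmetric $H'$ and diagonal $\Gamma'>0$, the matrix $G'=(H'-E-i\Gamma')^{-1}$ satisfies
\begin{equation}\label{eq:sum}
\int_\R G'\,\Gamma'\,G'^*\,\dd E=\pi.
\end{equation}
Indeed, let $U_t=e^{-it(H'-i\Gamma')}$, which decays exponentially. By Plancherel's theorem the integral equals $2\pi\int_0^{+\infty}U_t\Gamma'U_t^*\,\dd t$, and $\frac{\dd}{\dd t}U_tU_t^*=-2U_t\Gamma'U_t^*$.

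Take $u=w+\chi$ from Lemma \ref{lem:corr}; it does not depend on $E$. Let $H'=\Delta_\Lambda+\alpha$, $\Gamma'=\eta+\gamma$ and $S'=S(H'-E,\Gamma')$. Since $[G',u]=G'[u,\Delta_\Lambda]G'$, we have
\[
[S',u]=(S'-1)\,J\,G'\,\Gamma'^{1/2},\qquad J=\Gamma'^{-1/2}[u,\Delta_\Lambda].
\]
The commutator $[u,\Delta_\Lambda]$ vanishes on weak edges, so $\|J\|_2^2\leq2\cD(u)/\delta$. Also $\|S'-1\|\leq2$. By Corollary \ref{cor:compare} and \eqref{eq:sum},
\[
\int_\R\E_\xi\|[S,u]\|_2^2\,\dd E\leq\int_\R\|[S',u]\|_2^2\,\dd E\leq4\pi\|J\|_2^2\leq\frac{8\pi}{\delta}\cD(u).
\]
Next, $G$ is normal and $\int_\R GG^*\dd E=\pi/\eta$. Hence
\[
\int_\R\|[S,\chi]\|_2^2\,\dd E\leq8\eta^2\int_\R\bigl(\|G\chi\|_2^2+\|\chi G\|_2^2\bigr)\dd E=16\pi\eta\|\chi\|_2^2.
\]
The lemma follows from $[S,w]=[S,u]-[S,\chi]$ and Lemma \ref{lem:corr}, because $\cD(u)\leq\sum_b\varphi(|\nabla_bu|)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:diff}]
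(i) Theorem \ref{thm:main} (ii) gives $4\eta^2\,\E\|[G,w]\|_2^2\leq2C_0|\Lambda|$. Apply Lemma \ref{lem:limit} with $f(v)=(v-E-i\eta)^{-1}$.

(ii) By the Leibniz rule for commutators and unitarity, $m$ is subadditive. Thus $m(t)^2\leq2m(t')^2+2m(t-t')^2$ for $0\leq t'\leq t$. For $t\geq1$, we average over $t'$ and use \eqref{eq:planch} and Lemma \ref{lem:int} with $\eta=1/t$:
\[
m(t)^2\leq\frac4t\int_0^tm(t')^2\,\dd t'\leq\frac{4e^2}{t}\int_0^{+\infty}e^{-2t'/t}m(t')^2\,\dd t'\leq\frac{e^2C}{2\pi}\,t\,\cD(w).
\]
For $t\leq1$, \eqref{eq:ball} gives $m(t)^2\leq2t\,\cD(w)$. Apply Lemma \ref{lem:limit} with $f(v)=e^{-itv}$.
\end{proof}

\subsection{Recurrent graphs}

\begin{proof}[Proof of Theorem \ref{thm:rec}]
Fix a vertex $o$ and $\eps>0$. By recurrence, there is a finitely supported $w$ with $w_o=1$ and $\cD(w)<\eps$, see \cite[Chapter 2]{LP16}. Denote its support by $B$. For $z=E+i\eta$ with $\eta>0$, put $g_y(z)=(H-z)^{-1}(o,y)$.

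We apply Theorem \ref{thm:main} (ii) on a finite set $\Lambda\supset B$, with $\Gamma=\eta+\mathbf 1_{\{o\}}$. By the resolvent identity,
\[
(H_\Lambda-E-i\Gamma)^{-1}(o,y)=\frac{(H_\Lambda-z)^{-1}(o,y)}{1-i\,(H_\Lambda-z)^{-1}(o,o)},
\]
and the denominator has real part at least $1$. In $\|[S,w]\|_2^2$ we keep only the entries $(o,y)$ with $y\notin B$. Letting $\Lambda$ exhaust the graph, we obtain from \eqref{eq:src} and Fatou's lemma that
\[
\E\,\frac{\eta\sum_{y\notin B}|g_y(z)|^2}{|1-ig_o(z)|^2}\leq C_0\eps.
\]
The numerator equals $\Im g_o(z)-\eta\sum_{y\in B}|g_y(z)|^2$.

Each $g_y$ is the Cauchy transform of a finite measure. By Fubini's theorem, for almost every $E$ all the limits $g_y(E+i0)$ exist and are finite almost surely. For such $E$, letting $\eta\to0$ gives
\[
\E\,\frac{\Im g_o(E+i0)}{|1-ig_o(E+i0)|^2}\leq C_0\eps.
\]
As $\eps$ is arbitrary, almost surely $\Im g_o(E+i0)=0$ for almost every $E$. The spectral measure of $H$ at $o$ then has no absolutely continuous part. This holds for each of the countably many vertices $o$.
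\end{proof}

\subsection{The Lloyd model}

\begin{proof}[Proof of Proposition \ref{prop:lloyd} (ii)]
We return to $\Lambda=\Lambda_n$ and $w=w_j$, and take $\gamma_x=\gamma$ for all $x$. Apply the second inequality of Corollary \ref{cor:compare} with $\Gamma=\eta$ and $u=w$, and integrate it over $E$. Both sides can be evaluated as in \eqref{eq:planch}, the right one with $\Delta_\Lambda+\alpha$ and $\eta+\gamma$ in place of $H_\Lambda$ and $\eta$. Together with \eqref{eq:ball}, this gives
\begin{align*}
\eta^2\int_0^{+\infty}e^{-2\eta t}m(t)^2\,\dd t&\leq(\eta+\gamma)^2\int_0^{+\infty}e^{-2(\eta+\gamma)t}\,2t^2\cD(w)\,\dd t\\
&=\frac{\cD(w)}{2(\eta+\gamma)}.
\end{align*}
Sum over $j$, divide by $|\Lambda_n|$, and use Lemma \ref{lem:limit} together with Fatou's lemma in the variable $t$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AG98} M.~Aizenman and G.~M. Graf, \emph{Localization bounds for an electron gas}, J. Phys. A \textbf{31} (1998), 6783--6806.

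\bibitem{AW15} M.~Aizenman and S.~Warzel, \emph{Random Operators: Disorder Effects on Quantum Spectra and Dynamics}, American Mathematical Society, 2015.

\bibitem{BBR12} S.~Bachmann, M.~Butz and W.~De Roeck, \emph{Disordered quantum wires: microscopic origins of the DMPK theory and Ohm's law}, J. Stat. Phys. \textbf{148} (2012), 164--189.

\bibitem{Be97} C.~W.~J. Beenakker, \emph{Random-matrix theory of quantum transport}, Rev. Mod. Phys. \textbf{69} (1997), 731--808.

\bibitem{BKS25} S.~Belinschi, B.~Ko\l{}odziejek and K.~Szpojankowski, \emph{Free perpetuities I: existence, subordination and tail asymptotics}, arXiv preprint, 2025.

\bibitem{BGV15} I.~Binder, M.~Goldstein and M.~Voda, \emph{On fluctuations and localization length for the Anderson model on a strip}, J. Spectr. Theory \textbf{5} (2015), 193--225.

\bibitem{BDH25} A.~Black, R.~Drogin and F.~Hern\'andez, \emph{Self-consistent equations and quantum diffusion for the Anderson model}, arXiv preprint, 2025.

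\bibitem{BW89} F.~F. Bonsall and D.~Walsh, \emph{Vanishing $l^1$-sums of the Poisson kernel, and sums with positive coefficients}, Proc. Edinburgh Math. Soc. \textbf{32} (1989), 431--447.

\bibitem{Bo13} J.~Bourgain, \emph{A lower bound for the Lyapunov exponents of the random Schr\"odinger operator on a strip}, J. Stat. Phys. \textbf{153} (2013), 1--9.

\bibitem{CT73} J.~M. Combes and L.~Thomas, \emph{Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators}, Comm. Math. Phys. \textbf{34} (1973), 251--270.

\bibitem{DP90} J.~L. D'Amato and H.~M. Pastawski, \emph{Conductance of a disordered linear chain including inelastic scattering events}, Phys. Rev. B \textbf{41} (1990), 7411--7420.

\bibitem{Do82} O.~N. Dorokhov, \emph{Transmission coefficient and the localization length of an electron in $N$ bound disordered chains}, JETP Lett. \textbf{36} (1982), 318--321.

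\bibitem{Dr25} R.~Drogin, \emph{Localization of one-dimensional random band matrices}, arXiv preprint, 2025.

\bibitem{FK60} H.~Furstenberg and H.~Kesten, \emph{Products of random matrices}, Ann. Math. Statist. \textbf{31} (1960), 457--469.

\bibitem{GM89} I.~Ya. Goldsheid and G.~A. Margulis, \emph{Lyapunov indices of a product of random matrices}, Russian Math. Surveys \textbf{44} (1989), no.~5, 11--71.

\bibitem{HS09} U.~Haagerup and H.~Schultz, \emph{Invariant subspaces for operators in a general $\mathrm{II}_1$-factor}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{109} (2009), 19--111.

\bibitem{HN96} N.~Hatano and D.~R. Nelson, \emph{Localization transitions in non-Hermitian quantum mechanics}, Phys. Rev. Lett. \textbf{77} (1996), 570--573.

\bibitem{Ll69} P.~Lloyd, \emph{Exactly solvable model of electronic states in a three-dimensional disordered Hamiltonian: non-existence of localized states}, J. Phys. C \textbf{2} (1969), 1717--1725.

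\bibitem{LP16} R.~Lyons and Y.~Peres, \emph{Probability on Trees and Networks}, Cambridge University Press, 2016.

\bibitem{MPK88} P.~A. Mello, P.~Pereyra and N.~Kumar, \emph{Macroscopic approach to multichannel disordered conductors}, Ann. Physics \textbf{181} (1988), 290--317.

\bibitem{Na94} Yu.~V. Nazarov, \emph{Limits of universality in disordered conductors}, Phys. Rev. Lett. \textbf{73} (1994), 134--137.

\bibitem{OAI26} OpenAI, \emph{Absolutely continuous spectrum for weak-disorder Anderson models in dimensions at least three}, preprint, 2026, \texttt{github.com/openai/math}.

\bibitem{Po24} R.~Poudevigne-Auboiron, \emph{Monotonicity and phase transition for the VRJP and the ERRW}, J. Eur. Math. Soc. \textbf{26} (2024), 789--816.

\bibitem{RS80} M.~Reed and B.~Simon, \emph{Methods of Modern Mathematical Physics I: Functional Analysis}, Academic Press, 1980.

\bibitem{Sc09} J.~Schenker, \emph{Eigenvector localization for random band matrices with power law band width}, Comm. Math. Phys. \textbf{290} (2009), 1065--1097.

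\bibitem{Si00} B.~Simon, \emph{Schr\"odinger operators in the twenty-first century}, in: Mathematical Physics 2000, Imperial College Press, 2000, 283--288.

\bibitem{Th77} D.~J. Thouless, \emph{Maximum metallic resistance in thin wires}, Phys. Rev. Lett. \textbf{39} (1977), 1167--1169.

\end{thebibliography}

\end{document}
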